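\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[ruled,vlined]{algorithm2e}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\tO}{\tilde O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title{Approximate Triangle Counting via Signed Vertex Sampling\\ and Thin Matrix Products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a graph with $n$ vertices, $m$ edges and $T$ triangles. T\v{e}tek showed how to approximate $T$ within a factor of $1\pm\epsilon$ in time $n^{\omega+o(1)}/T^{\omega-2}\cdot\mathrm{poly}(1/\epsilon)$. Censor-Hillel, Even and Vassilevska Williams lowered this to $\mathrm{poly}(1/\epsilon)$ times the cost of an $n\times\frac nT\times n$ matrix product. We show that, up to a factor of $n^{o(1)}$, the cost of one $n\times\frac{n}{\epsilon^2T}\times n$ product suffices. This holds for every $\epsilon$, with no further dependence on $\epsilon$. With current matrix multiplication bounds, our running time is unconditionally optimal in all of $n$, $T$ and $\epsilon$ whenever $\epsilon^2T\ge\sqrt n$.

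For sparse graphs we improve the exponent already for constant $\epsilon$. Write $\epsilon^2T=m^{1/2-\Delta}$. Previous algorithms need time $m^{1+2\Delta/3}$ even if $\omega=2$, while the known lower bound is $\Omega(m)$. We beat the exponent $1+2\Delta/3$ for all $0<\Delta\le0.046$. As $\Delta\to0$, our running time is $m^{1+O(\Delta^2\log^2(1/\Delta))}$.
\end{abstract}

\section{Introduction}

Triangle counting is a standard test case both for sampling and for algebraic graph algorithms. Matrix multiplication gives the exact count in time $\tO(n^\omega)$, or $\tO(m^{2\omega/(\omega+1)})$ \cite{AYZ}.\footnote{Time $\tO(F)$ means that, for every fixed $\eta>0$, the algorithm can be implemented in time $O(Fn^\eta)$. This notation never hides a dependence on $\epsilon$.} Sampling gives a $(1\pm\epsilon)$-approximation in time $O(n^3/(\epsilon^2T))$, or $\tO(m^{3/2}/(\epsilon^2T))$ \cite{ELRS,AKK}.

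T\v{e}tek \cite{Tetek} combined the two techniques. His main theorem gives running time
\[
\tO\Big(\frac{n^\omega}{(\epsilon^2T)^{\omega-2}}+\frac{n^2}{\epsilon^6T^{2/3}}\Big).
\]
Censor-Hillel, Even and Vassilevska Williams \cite{CEV24} improved this with rectangular matrix multiplication. Their bound is conditionally optimal for dense graphs and constant $\epsilon$. Two questions remain. What is the cost of high accuracy? Can sparse graphs be handled faster than by running the dense algorithm on the vertices of high degree?

We address both. The earlier algorithms search for vertices that lie in many triangles and treat them separately, which costs extra powers of $1/\epsilon$. We avoid this search. A fixed signed combination of triangle counts in $O(\log^2n)$ sampled subgraphs has a variance that does not depend on how the triangles overlap. In a sparse graph, the expensive counts in this combination ask for few entries of a thin matrix product, and we compute those entries without forming the product.

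\paragraph{The setting.} We use a word RAM with $O(\log n)$-bit words. In Section~\ref{sec:dense} the algorithm may test the adjacency of two vertices in constant time. In Section~\ref{sec:sparse} it is given the list of edges, and there are no isolated vertices.

\subsection{Our results}

Let $\omega(a,b,c)$ be the exponent of multiplying an $n^a\times n^b$ matrix by an $n^b\times n^c$ matrix. Define
\[
M(n,\tau)=\begin{cases}
n^\omega&\text{if }\tau<1,\\
n^{\omega(1,\,1-\log_n\tau,\,1)}&\text{if }1\le\tau\le n,\\
\max(1,n^3/\tau)&\text{if }\tau>n.
\end{cases}
\]
Our first algorithm (Theorem~\ref{thm:dense}) runs in expected time $\tO(M(n,\epsilon^2T))$ for every $\epsilon\in(0,1)$. For example, if $T=\Theta(n^3)$ and $\epsilon=n^{-5/4}$, it takes time $\tO(n^2)$. For these parameters, none of the earlier approximation bounds beats exact counting.

Our second algorithm (Theorem~\ref{thm:sparse}) is for sparse graphs. For constant $\epsilon$ and $T=m^\beta$ with fixed $0.454\le\beta<1/2$, it is polynomially faster than $m^{4/3}/T^{2/3}$. The latter is what the algorithms of \cite{Tetek,CEV24} would achieve if $\omega=2$. As $\beta\to1/2$, our exponent is tangent to the linear lower bound.

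\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|l|l|}\hline
&Dense&Sparse, $\epsilon^2T=m^{1/2-\Delta}$, $\Delta$ small\\\hline
This work&$M(n,\epsilon^2T)$&$m^{1+O(\Delta^2\log^2(1/\Delta))}$\\
Sampling&$n^3/(\epsilon^2T)$&$m^{1+\Delta}$\\
\cite{Tetek}&$n^\omega/(\epsilon^2T)^{\omega-2}+n^2/(\epsilon^6T^{2/3})$&$m^{1+2\Delta(\omega-1)/(\omega+1)}\,\mathrm{poly}(1/\epsilon)$\\
\cite{CEV24,CEV25}&$M(n,T)\,\mathrm{poly}(1/\epsilon)$&$m^{1+2\Delta/3}\,\mathrm{poly}(1/\epsilon)$\\
Lower bound&$\min(n^2,n^3/(\epsilon^2T))$&$m$\\\hline
\end{tabular}
\caption{Running times, up to factors of $n^{o(1)}$.}
\end{table}

\subsection{Related work}

\paragraph{Algorithms.} The main theorem of \cite{CEV24} is stated for constant $\epsilon$, and its procedure for counting triangles through heavy vertices takes time $\tO(n^2/\epsilon^3)$. The framework of \cite{CEV25} reduces approximate triangle counting to $\tO(\epsilon^{-6})$ detection problems on tripartite subgraphs whose part sizes have product $\tO(n^3/(\epsilon^6T))$. We use $O(\log^2n)$ exact counting problems with product $\tO(n^3/(\epsilon^2T))$.

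The sparse algorithms of \cite{Tetek,CEV24} run the dense algorithm on the $N$ vertices of highest degree and sample elsewhere. For $T\le\sqrt m$, their bounds are at best of order $\min_N(m^2/(NT)+N^2)=\Theta(m^{4/3}/T^{2/3})$.\footnote{The closed form quoted for sparse graphs in \cite{CEV24} does not include the additive quadratic term of their dense bound. That term dominates when $T$ is near $\sqrt m$.}

The signed combination we use is the sparse-grid combination formula of numerical analysis \cite{Smolyak,GSZ}, which also underlies multi-index Monte Carlo \cite{HNT}. We apply it to nested vertex samples.

\paragraph{Lower bounds.} Approximating $T$ takes $\Omega(\min(m,m^{3/2}/T))$ queries \cite{ELRS,ER}. Assadi and Nguyen \cite{AN} established the additional factor $\epsilon^{-2}$ in the second term. Under a hypothesis on triangle detection in unbalanced graphs, time $M(n,T)^{1-o(1)}$ is necessary for constant $\epsilon$ \cite{CEV24}.

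\paragraph{Fast matrix multiplication.} The function $\omega(a,b,c)$ is symmetric, convex, nondecreasing and $1$-Lipschitz in each argument \cite{LR}. We use $\omega(1,0.32,1)=2$ \cite{VXXZ}. The recent bound $\omega\le9/4$ \cite{OpenAI} was extended in \cite{Uz,ABZ} to
\begin{equation}\label{eq:rect}
\omega(1,k,1)=2\quad(0\le k\le\tfrac12),\qquad \omega(1,k,1)\le1+k+\frac1{4k}\quad(\tfrac12\le k\le1).
\end{equation}
Our algorithms do not depend on \eqref{eq:rect}; we use it only to evaluate $M$.

Alman and Vassilevska Williams discovered that a few entries of a thin product can be computed in less time than it takes to write down the product. For $0<\delta\le1/8$ and $0\le\gamma\le1/2$, let $\mathcal P(\delta,\gamma)$ be the following statement.
\begin{quote}
If $D\le N^\delta$ and $A,B\in\{0,1\}^{N\times D}$, then any prescribed set of at most $N^2/\sqrt D$ entries of $AB^{\mathsf T}$ can be computed in time $\tO(N^2/D^\gamma)$.
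\end{quote}

\begin{theorem}[{\cite[Theorem 1]{AV}}]\label{thm:av}
$\mathcal P(1/18,\,0.063)$ holds. For every $\delta<0.1204$, there is a $\gamma>0$ such that $\mathcal P(\delta,\gamma)$ holds.
\end{theorem}

Subsequent work \cite{Maj,Beyond} treats larger $D$. We need the opposite regime, in which $\delta$ is small and $\gamma$ is very close to $1/2$.

\subsection{Technical overview}

\paragraph{Triangle counting in dense graphs.} Take three copies of the vertex set and repeatedly halve each at random. The change in the rescaled triangle count caused by one halving is a martingale difference. Taking differences in all three copies at once splits $T$ into mutually orthogonal terms, and different triangles are uncorrelated within each term. The terms that involve large samples are expensive to compute but have small variance, so we drop them. The rest telescopes to a short sum of counts in small samples.

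\paragraph{Triangle counting in sparse graphs.} After the usual split by degree, the only costly samples are those with one very small part. We give a bilinear identity that expresses each entry of a thin product through one inner product a quarter as long and a few inner products shared by many entries. We apply it recursively. Along each branch of the recursion, either the inner products become trivial, or they become so widely shared that we can afford to tabulate them.

The division into private and shared products follows \cite{AV}, where it is applied to Sch\"onhage's identity \cite{Sch}. Our identity is modelled on a Fourier form of Sch\"onhage's, in the spirit of \cite{CKSU}. It replaces coordinate directions by exponentially many nearly disjoint directions, as in matching vector codes \cite{Yek,Efr}.

\subsection{Notation}

Logarithms are binary. A \emph{$\tau$-estimator} of a number $T\ge0$ is a random variable with mean $T$ and variance at most $\tau T$. We fix an order on the vertex set $V$. A \emph{box} is a triple $(U_1,U_2,U_3)$ of subsets of $V$. Its \emph{count} is the number of triples $(u,v,w)\in U_1\times U_2\times U_3$ with $u<v<w$ that form a triangle. The count equals $\operatorname{tr}(ABC)$ for three $0/1$ matrices indexed by $U_1\times U_2$, $U_2\times U_3$ and $U_3\times U_1$, each with at most $m$ ones.

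\section{Triangle counting in dense graphs}\label{sec:dense}

\subsection{Signed vertex sampling}

The estimator works for any sum over a product set. Let $V_1,\dots,V_k$ be disjoint finite sets and let $f:V_1\times\dots\times V_k\to\mathbb R$. For $\alpha\in\Z_{\ge0}^k$, let $|\alpha|$ be the sum of the coordinates of $\alpha$ and let $z(\alpha)$ be the number of nonzero coordinates.

\begin{algorithm}[H]
Give each $v\in V_1\cup\dots\cup V_k$ an independent level $\ell(v)\in\Z_{\ge0}$ with $P(\ell(v)\ge i)=2^{-i}$\;
Let $V_r^i=\{v\in V_r:\ell(v)\ge i\}$\;
\For{$\alpha\in\Z_{\ge0}^k$ with $L\le|\alpha|<L+k$}{
$Z_\alpha\leftarrow2^{|\alpha|}\sum_{x\in V_1^{\alpha_1}\times\dots\times V_k^{\alpha_k}}f(x)$\;}
\Return{$\hat Z=\sum_{j=0}^{k-1}(-1)^j\sum_{|\alpha|=L+j}\binom{z(\alpha)-1}{j}Z_\alpha$}
\caption{Estimate $\sum_xf(x)$, given an integer $L\ge1$}\label{alg:signed}
\end{algorithm}

\begin{lemma}\label{lem:signed}
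The output of Algorithm~\ref{alg:signed} satisfies $E(\hat Z)=\sum_xf(x)$ and
\[
\operatorname{Var}(\hat Z)=\sum_{|\alpha|<L}2^{|\alpha|}\sum_xf(x)^2\le L^{k-1}2^L\sum_xf(x)^2.
\]
\end{lemma}

\begin{proof}
Define $Z_\alpha$ by the same formula for all $\alpha$, so that $Z_0=\sum_xf(x)$. Put
\[
d_i(v)=2^i\,\mathbf 1[\ell(v)\ge i]-2^{i+1}\,\mathbf 1[\ell(v)\ge i+1].
\]
This is $0$ if $\ell(v)<i$. It is $2^i$ if $\ell(v)=i$ and $-2^i$ if $\ell(v)>i$, and these two events each have probability $2^{-i-1}$. Hence $E(d_i(v))=0$ and $E(d_i(v)^2)=2^i$. For $i<i'$, the variable $d_i(v)$ is constant on the event $d_{i'}(v)\ne0$, so $E(d_i(v)d_{i'}(v))=0$. Variables belonging to different elements are independent.

It follows that the products $\prod_rd_{\alpha_r}(x_r)$, indexed by the pairs $(\alpha,x)$, have mean zero and second moment $2^{|\alpha|}$, and are pairwise orthogonal. Indeed, the expectation of a product of two of them factors over $r$, and a coordinate in which the two pairs differ contributes a zero factor.

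Let
\[
Y_\alpha=\sum_xf(x)\prod_{r=1}^kd_{\alpha_r}(x_r)=\sum_{S\subseteq[k]}(-1)^{|S|}Z_{\alpha+\mathbf 1_S}.
\]
The stated mean and variance follow once we prove that
\begin{equation}\label{eq:tele}
\hat Z=Z_0-\sum_{|\alpha|<L}Y_\alpha.
\end{equation}
The coefficient of $Z_\beta$ in $\sum_{|\alpha|<L}Y_\alpha$ is the sum of $(-1)^{|S|}$ over the subsets $S$ of the support of $\beta$ with $|S|>|\beta|-L$. This is $1$ for $\beta=0$ and $0$ for $0<|\beta|<L$. For $|\beta|=L+j$ with $j\ge0$, it is
\[
\sum_{s>j}(-1)^s\binom{z(\beta)}s=-(-1)^j\binom{z(\beta)-1}j,
\]
which vanishes for $j\ge k$. This proves \eqref{eq:tele}. For the final inequality, note that each $s<L$ has at most $L^{k-1}$ vectors $\alpha$ with $|\alpha|=s$.
\end{proof}

\subsection{Counting triangles}

\begin{lemma}\label{lem:boxes}
Let $1\le\tau\le n$. A $\tau$-estimator of $T$ can be computed in expected time $\tO(n)$ from the counts of an expected $O(\log^2n)$ boxes. Each box has part sizes bounded by known integers $n_1,n_2,n_3\le n$ with
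\[
\frac{n^3}{4\tau}\le n_1n_2n_3=O\Big(\frac{n^3\log^2n}{\tau}\Big).
\]
\end{lemma}

\begin{proof}
If $\tau<2$, use the box $(V,V,V)$. Otherwise let $L$ be the largest integer with $L^22^L\le\tau$, so that $2^L=\Omega(\tau/\log^2n)$. Run Algorithm~\ref{alg:signed} on three copies of $V$. Set $f(u,v,w)=1$ if $u<v<w$ form a triangle, and $f(u,v,w)=0$ otherwise. Since $\sum f=\sum f^2=T$, the output is a $\tau$-estimator.

The algorithm uses $O(L^2)$ vectors $\alpha$. For each of them, cut $V_r^{\alpha_r}$ into as few pieces as possible of size at most $n_r=\lceil n2^{-\alpha_r}\rceil$. The expected number of pieces is at most $2$. The three sets are independent, so there are at most $8$ boxes in expectation. Finally, $L\le|\alpha|\le L+2$ and $n2^{-\alpha_r}\ge1/4$, which gives both bounds on $n_1n_2n_3$.
\end{proof}

\begin{proposition}\label{prop:dense}
For every $\tau\ge1$, a $\tau$-estimator of $T$ can be computed in expected time $\tO(M(n,\tau))$.
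\end{proposition}

\begin{proof}
If $\tau>n$, average $n^3f(x)$ over $\lceil n^3/\tau\rceil$ independent uniform triples $x$, with $f$ as above.

If $\tau\le n$, consider a box from Lemma~\ref{lem:boxes}. Write $n_r=n^{1-c_r}$ and $c=c_1+c_2+c_3$. Then $c_r\ge0$ and $c\ge\log_n\tau-o(1)$. By enlarging the $n_r$ if necessary, we may also assume $c\le1$. The vector $(1-c_1,1-c_2,1-c_3)$ is a convex combination of the three permutations of $(1,1-c,1)$. Therefore
\[
\omega(1-c_1,1-c_2,1-c_3)\le\omega(1,1-c,1)\le\omega(1,1-\log_n\tau,1)+o(1).
\]
One matrix product gives the count of the box within the claimed time. The bound is uniform in the shape: rounding the three exponents up to a fixed fine grid leaves finitely many multiplication algorithms to use.
\end{proof}

\subsection{Removing advice}

The right value of $\tau$ is about $\epsilon^2T$, which is unknown. We find it by a geometric search, as in \cite{ELRS,Tetek}.

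\begin{lemma}\label{lem:advice}
Let $F$ be nonincreasing with $1\le F\le n^3$. Suppose that, for every $\tau\ge1$, a $\tau$-estimator of $T$ can be computed in expected time $\tO(F(\tau))$. Then, given $\epsilon\in(0,1)$, one can compute a $(1\pm\epsilon)$-approximation of $T$ with probability at least $2/3$. The expected time is $\tO(F(\epsilon^2T))$ if $\epsilon^2T\ge1$, and $\tO(F(1)+n^\omega)$ otherwise.
\end{lemma}

\begin{proof}
For $t=n^3,n^3/2,n^3/4,\dots$, set $\tau=4\epsilon^2t$. If $\tau<1$, count the triangles exactly and stop. Otherwise let $\mu_t$ be the median of $\Theta(\log n)$ independent trials, each the average of $128$ independent $\tau$-estimators. If $\mu_t\ge t$, return $\mu_t$. There are $O(\log n)$ rounds.

A trial has variance at most $\epsilon^2tT/32$. By the inequalities of Chebyshev and Chernoff, with probability at least $1-n^{-4}$ every round satisfies
\[
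|\mu_t-T|\le\epsilon\sqrt{tT/8}.
\]
Assume this event. If $t>2T$, then $\mu_t<3t/4$. So a median is returned only when $t\le2T$, and then its error is at most $\epsilon T/2$. If $t\le T/2$, then $\mu_t\ge3T/4\ge t$. So every round that is reached has $t>T/4$, and hence $\tau>\epsilon^2T$. The rounds with $t>T/4$ have the claimed total expected cost. Later rounds are reached with probability at most $n^{-4}$, use fresh randomness, and cost $\tO(n^3)$ each in expectation.
\end{proof}

Proposition~\ref{prop:dense} and Lemma~\ref{lem:advice} give our first main result.

\begin{theorem}\label{thm:dense}
There is an algorithm that, given an $n$-vertex graph and any $\epsilon\in(0,1)$, returns a $(1\pm\epsilon)$-approximation of the number $T$ of triangles with probability at least $2/3$. Its expected running time is $\tO(M(n,\epsilon^2T))$.
\end{theorem}

Substituting \eqref{eq:rect} gives explicit exponents.

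\begin{corollary}\label{cor:explicit}
If $\epsilon^2T=n^t$ with $0\le t\le1/2$, the expected running time is $\tO\big(n^{2+(1-2t)^2/(4-4t)}\big)$. If $\epsilon^2T\ge\sqrt n$, it is $\tO\big(\min(n^2,n^3/(\epsilon^2T))\big)$.
\end{corollary}

\subsection{Optimality}

The second bound in Corollary~\ref{cor:explicit} is optimal up to a factor of $n^{o(1)}$. The argument follows \cite{ER,AN}; we include it to cover our range of parameters.

\begin{proposition}
Let $n$ be large, $0<\epsilon\le1/10$ and $10^6\le T\le n^3/1000$. Consider an algorithm that $(1\pm\epsilon)$-approximates the number of triangles with probability $2/3$ using pair, degree, neighbor and random edge queries. On some $n$-vertex graph with $\Theta(T)$ triangles, it makes $\Omega(\min(n^2,n^3/(\epsilon^2T)))$ queries in expectation.
\end{proposition}

\begin{proof}
Put $r=\lfloor n/5\rfloor$, $c=\min(r,\lfloor T/10^6\rfloor)$ and $w=T/c\ge10^6$. For $x\in\{0,1\}^{r\times r}$, take vertices $a_i,a_i',b_i,b_i'$ for $i\in[r]$. Insert the edges $a_ib_j,a_i'b_j'$ if $x_{ij}=1$, and $a_ib_j',a_i'b_j$ otherwise. Add $c$ vertices adjacent to all $a_i$ and all $b_j$, and pad with isolated vertices. The graph has $c|x|$ triangles, where $|x|$ is the number of ones. Its degrees do not depend on $x$, and each query can be answered from one bit of $x$.

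Let $p=w/r^2\le1/4$ and $\epsilon'=\max(\epsilon,100/\sqrt w)\le1/10$. Draw the bits independently, either all with mean $p$ or all with mean $(1+5\epsilon')p$. By Chebyshev's inequality, $|x|$ is within $\epsilon'w/2$ of its mean with probability at least $0.999$ in both cases.

Suppose that the algorithm makes at most $Q$ expected queries on each such graph. Stop it after $100Q$ queries and compare its answer with $(1+2\epsilon')T$. This identifies the distribution with probability at least $0.65$. Each new bit contributes $O(\epsilon'^2p)$ to the Kullback--Leibler divergence between the two transcripts. Pinsker's inequality gives
\[
Q=\Omega\big(1/(\epsilon'^2p)\big)=\Omega\big(\min(r^2,\ r^2/(\epsilon^2w))\big).
\]
Either $w=T/r$ or $w=O(1)$, and the claim follows.
\end{proof}

For $\epsilon^2T<\sqrt n$, the conditional lower bound of \cite{CEV24} rules out any polynomially better bound that depends only on $n$ and $\epsilon^2T$. In this range we do not prove a matching lower bound for each polynomially small $\epsilon$ separately.

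\section{Triangle counting in sparse graphs}\label{sec:sparse}

We first prove $\mathcal P(\delta,\gamma)$ with $\gamma=1/2-O(\delta\log^2(1/\delta))$. We then reduce approximate triangle counting to this statement.

\subsection{Shortening inner products}

Fix an integer $g\ge20$; constants in this and the next subsection may depend on $g$. Put
\[
q=3g,\qquad K=2^g,\qquad\Gamma=\Z_q^{48g},\qquad R=\{0,\dots,g-1\},\qquad\Lambda=\{g,\dots,3g-1\}.
\]
Thus $\Z_q$ is the disjoint union of $R$ and $\Lambda$. Let $\zeta$ be a primitive $q$-th root of unity.

There are $K$ words in $[16]^{3g}$ such that any two agree in fewer than $g$ positions. They can be chosen greedily, since each word excludes at most a $\binom{3g}g16^{-g}\le2^{-g}$ fraction of all words. View these words as $3g$-element subsets $S_1,\dots,S_K$ of $[3g]\times[16]$. Let $v_\kappa\in\Gamma$ be the indicator vector of $S_\kappa$. For $l\in\Lambda$, let $u_{\kappa,l}\in\Gamma$ be the indicator vector of the first $l$ elements of $S_\kappa$. Then
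\begin{equation}\label{eq:design}
\ip{u_{\kappa,l}}{v_\kappa}=l,\qquad\ip{u_{\kappa',l}}{v_\kappa}\in R\quad\text{for }\kappa'\ne\kappa.
\end{equation}

Consider vectors $a(\kappa,i)$ for $(\kappa,i)\in[K]\times\Gamma$ and $b(j)$ for $j\in\Gamma$. Each has $4g^2$ coordinates, indexed by $\Lambda^2$. For each \emph{cell} $(s,t,x,y)\in\Z_q^2\times\Gamma^2$, define the linear forms
\begin{align*}
X_{s,t}(x,y)&=\sum_{\kappa'\in[K]}\sum_{l,l'\in\Lambda}a_{l,l'}(\kappa',x-sv_{\kappa'})\,\zeta^{\ip{u_{\kappa',l}}x+\ip{u_{\kappa',l'}}y},\\
Y_{s,t}(x,y)&=\sum_{\kappa'\in[K]}\sum_{l,l'\in\Lambda}b_{l,l'}(y-tv_{\kappa'})\,\zeta^{-\ip{u_{\kappa',l}}x-\ip{u_{\kappa',l'}}y}.
\end{align*}
There are $K|\Gamma|^2$ \emph{positions} $(\kappa,i,j)$, but only $q^2|\Gamma|^2$ cells. All inner products below are bilinear, without complex conjugation.

\begin{lemma}\label{lem:identity}
For every position $o=(\kappa,i,j)$, there are vectors $a^o$ and $b^o$ of length $g^2$, linear in the $a$'s and in the $b$'s respectively, such that
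\[
\ip{a(\kappa,i)}{b(j)}=\frac1{q^2}\sum_{s,t\in\Z_q}(X_{s,t}Y_{s,t})(i+sv_\kappa,\,j+tv_\kappa)-\ip{a^o}{b^o}.
\]
All coefficients lie in $\Z[\zeta,1/q]$.
\end{lemma}

\begin{proof}
Take Fourier expansions in $(s,t)$:
\begin{align*}
X_{s,t}(i+sv_\kappa,j+tv_\kappa)&=\sum_{l,l'\in\Z_q}\hat X(l,l')\,\zeta^{sl+tl'},\\
Y_{s,t}(i+sv_\kappa,j+tv_\kappa)&=\sum_{l,l'\in\Z_q}\hat Y(l,l')\,\zeta^{-sl-tl'}.
\end{align*}
Let $\phi_{l,l'}=\zeta^{\ip{u_{\kappa,l}}i+\ip{u_{\kappa,l'}}j}$. By \eqref{eq:design}, the terms of $X$ with $\kappa'=\kappa$ are $a_{l,l'}(\kappa,i)\phi_{l,l'}\zeta^{sl+tl'}$. Each term with $\kappa'\ne\kappa$ is a function of $s$ times $\zeta^{t\rho}$ for some $\rho\in R$, so its frequencies lie in $\Z_q\times R$. Hence
\[
\hat X(l,l')=a_{l,l'}(\kappa,i)\,\phi_{l,l'}\ \text{ on }\Lambda\times\Lambda,\qquad\hat X=0\ \text{ on }R\times\Lambda.
\]
Likewise, each term of $Y$ with $\kappa'\ne\kappa$ is a function of $t$ times $\zeta^{-s\rho}$ for some $\rho\in R$. Hence
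\[
\hat Y(l,l')=b_{l,l'}(j)\,\phi_{l,l'}^{-1}\ \text{ on }\Lambda\times\Lambda,\qquad\hat Y=0\ \text{ on }\Lambda\times R.
\]
By orthogonality of characters, the average in the statement equals
\[
\sum_{\Z_q\times\Z_q}\hat X\hat Y=\ip{a(\kappa,i)}{b(j)}+\sum_{R\times R}\hat X\hat Y.
\]
Let $a^o$ and $b^o$ be the restrictions of $\hat X$ and $\hat Y$ to $R\times R$.
\end{proof}

\subsection{Computing few entries of a thin product}

\begin{lemma}\label{lem:thin}
For every fixed integer $g\ge20$, the statement $\mathcal P(\delta,\gamma)$ holds with
\[
\delta=\frac1{200g\log(3g)},\qquad\gamma=\frac12-\frac{3\log(3g)}{2g}.
\]
\end{lemma}

\begin{proof}
We may assume $D\ge2$. An \emph{instance} consists of a list of left vectors and a list of right vectors, all of the same length. Its \emph{entries} are the inner products of a left and a right vector. Its \emph{area} is the number of entries.

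\emph{One step.} Consider an instance whose length $d$ is divisible by $4g^2$. Group the left vectors into blocks of $K|\Gamma|$, the right vectors into blocks of $|\Gamma|$, and the coordinates into chunks of $4g^2$. We form child instances with one left vector per left block and one right vector per right block.
\begin{itemize}
\item Each position $o$ gives a \emph{private} child. Its vectors are the concatenations of $a^o$, respectively $b^o$, over all chunks. They have length $d/4$.
\item Each cell gives a \emph{shared} child. Its vectors list the values of $X$, respectively $Y$, at that cell over all chunks. We pad them with zeros to length $d/4$.
\end{itemize}
Sum Lemma~\ref{lem:identity} over the chunks. This expresses each entry of the parent through one entry of a private child and $q^2$ entries of shared children. The private children together have the same area as the parent. The shared children together have $q^2/K$ times that area.

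\emph{The recursion tree.} Let $h=\lceil\log_4D\rceil$. The root consists of the rows of $A$ and of $B$, padded to length $4g^2\cdot4^h=O(D)$. We apply the step recursively to depth $h$. As $q^2\le K$, a node has at most $Q=2K|\Gamma|^2$ children. We have
\[
\log Q=1+g+96g\log(3g)\le100g\log(3g),\qquad\text{so}\qquad Q^h=O\big(D^{(\log Q)/2}\big)=O(N^{1/4}).
\]
Adding $O(N^{1/4})$ zero vectors at the root makes all the divisions into blocks exact. The tree has $O(N^{1/4})$ nodes. Each has $\Omega(N^{3/4})$ and $O(N)$ vectors on either side. A coordinate of a child is a fixed linear combination of $O(1)$ coordinates of its parent. All instances can therefore be built in time $O(N^{5/4}D)=O(N^2/\sqrt D)$.

The depth is $O(\log N)$, so every number is a vector of $O(1)$ integers of $O(\log N)$ bits, divided by a known power of $q$. Arithmetic takes constant time, and a matrix product over these numbers reduces to $O(1)$ integer matrix products.

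\emph{Stored nodes.} Let $p=\lceil h/g\rceil$, so that $1\le p\le h$ and $K^p\ge2^h\ge\sqrt D$. Call a node \emph{stored} if its path from the root has exactly $p$ shared steps and ends with one. Put $P=(3g)^{3p}$. Then
\begin{equation}\label{eq:paths}
q^{2p}\sum_{j\le p}\binom hj\le(3g)^{2p}(3h/p)^p\le P=O\big(D^{3\log(3g)/(2g)}\big).
\end{equation}
There are $\binom hp$ choices for the levels of the shared steps. The stored nodes thus have total area
\[
O\Big(\binom hp(q^2/K)^pN^2\Big)=O(PN^2/\sqrt D).
\]
We compute all their entries. Their vectors have length $O(N^{0.01})$ and there are $\Omega(N^{3/4})$ of them on each side. Since $\omega(1,0.32,1)=2$, this takes time $\tO(PN^2/\sqrt D)$.

\emph{The prescribed entries.} Expand each prescribed entry down the tree. At a stored node, look up the value. At depth $h$, compute the inner product, which has constant length $4g^2$. A fixed pattern with $j$ shared steps produces $q^{2j}$ entries. By \eqref{eq:paths}, each prescribed entry therefore costs $O(hP)$ time. The total time is $\tO(PN^2/\sqrt D)=\tO(N^2/D^\gamma)$.
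\end{proof}

\subsection{Counting triangles}

We now combine the split by degree from \cite{AYZ,Tetek} with Lemma~\ref{lem:boxes}.

\begin{lemma}\label{lem:sparse}
Assume $\mathcal P(\delta,\gamma)$. Fix $\Delta\in(0,1/2]$ such that $x=\Delta/(3-4\gamma)$ satisfies $4x\le\delta(1/2+x)$. For $\tau=m^{1/2-\Delta}$, a $\tau$-estimator of $T$ can be computed in expected time $\tO(m^{1+\varphi})$, where
\[
\varphi=\frac{2-4\gamma}{3-4\gamma}\,\Delta.
\]
\end{lemma}

\begin{proof}
Note that $\varphi=\Delta-x=(2-4\gamma)x$. Put $N=\lceil m^{1/2+x}\rceil$ and $D=\lfloor m^{4x}\rfloor$. Then $D\le N^\delta$ and $m\le N^2/\sqrt D$. Since $\delta\le1/8$, we also have $D\le m^{0.08}$. Sort the adjacency lists. Call a vertex \emph{light} if its degree is at most $\theta=\lceil2m/N\rceil$. Fewer than $N$ vertices are not light.

\emph{Triangles with a light vertex.} Let their number be $T_L$. In one experiment, choose a uniform oriented edge $(v,u)$ and a uniform index $c\in[\theta]$. The experiment succeeds if $v$ has a $c$-th neighbor $w$, we have $u<w$, and $vuw$ is a triangle whose first light vertex is $v$. Each of the $T_L$ triangles corresponds to exactly one of the $2m\theta$ outcomes. Run $\lceil2m\theta/\tau\rceil$ experiments and multiply the fraction of successes by $2m\theta$. This gives a $\tau$-estimator of $T_L$ in time $\tO(m^2/(N\tau))=\tO(m^{1+\Delta-x})$.

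\emph{The other triangles.} Apply Lemma~\ref{lem:boxes} to the graph induced by the remaining vertices, padded to $N$ vertices. Consider one box, with its parts ordered so that $n_1\ge n_2\ge n_3$. Multiply the two matrices incident to the smallest part. The count of the box is the sum of at most $m$ known entries of this $n_1\times n_3\times n_2$ product.

If $n_3\le D$, then $\mathcal P(\delta,\gamma)$ gives these entries in time $\tO(N^2/D^\gamma)=\tO(m^{1+(2-4\gamma)x})$.

Suppose $n_3>D$. Then $n_2^2\ge n_1n_2n_3/N\ge N^2/(4\tau)\ge\sqrt m/4$, so $D=O(n_2^{0.32})$. Cut the smallest part into $\lceil n_3/D\rceil$ pieces of size at most $D$. The full product for each piece takes time $\tO(n_1n_2)$. The total is
\[
\tO(n_1n_2n_3/D)=\tO(N^3/(D\tau))=\tO(m^{1+\Delta-x}).
\]

We obtain a $\tau$-estimator of $T-T_L$ in expected time $\tO(m^{1+\varphi})$. It is independent of the first estimator, so their sum is a $\tau$-estimator of $T$.
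\end{proof}

\begin{theorem}\label{thm:sparse}
Fix $0<\Delta\le0.046$. There is an algorithm that, given a graph with $m$ edges and any $\epsilon\in(0,1)$, returns a $(1\pm\epsilon)$-approximation of $T$ with probability at least $2/3$. Whenever $\epsilon^2T\ge m^{1/2-\Delta}$, its expected running time is $\tO(m^{1+\varphi(\Delta)})$, where
\begin{enumerate}
\item[(a)] $\varphi(\Delta)<2\Delta/3$;
\item[(b)] $\varphi(\Delta)\le0.637\Delta$ if $\Delta\le0.019$;
\item[(c)] $\varphi(\Delta)=O(\Delta^2\log^2(1/\Delta))$ as $\Delta\to0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:advice}. Use the estimator of Lemma~\ref{lem:sparse} for every $\tau\ge m^{1/2-\Delta}$, and the exact count for smaller $\tau$. It remains to choose $(\delta,\gamma)$. We take the best of the following choices that applies.

For (a), use Theorem~\ref{thm:av} with $\delta=0.12$ and some $\gamma\in(0,0.001]$. The condition of Lemma~\ref{lem:sparse} reads $x\le0.06/3.88$, and we have $x\le0.046/2.996$, which is smaller.

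For (b), use $\delta=1/18$ and $\gamma=0.063$. The condition reads $x\le1/142$, and we have $x\le0.019/2.748$, which is smaller. We get $\varphi=(1.748/2.748)\Delta\le0.637\Delta$.

For (c), let $g$ be the largest integer with $g\log(3g)\le1/(1600\Delta)$. For small $\Delta$ we have $g\ge20$ and $g=\Theta(1/(\Delta\log(1/\Delta)))$. Take $\delta$ and $\gamma$ from Lemma~\ref{lem:thin}. Then $4x\le4\Delta\le\delta/2$, so Lemma~\ref{lem:sparse} applies and gives
\[
\varphi\le(2-4\gamma)\Delta=\frac{6\Delta\log(3g)}g=O(\Delta^2\log^2(1/\Delta)).\qedhere
\]
\end{proof}

We have not optimized the constant in (c), and it is large.

\subsection{Optimality}

For constant $\epsilon$ and $T=m^{1/2-\Delta}$, every algorithm needs $\Omega(m)$ time \cite{ELRS,ER}. The optimal exponent therefore lies between $1$ and $1+O(\Delta^2\log^2(1/\Delta))$. In particular, there is no constant $c>0$ for which $\Omega(m(\sqrt m/T)^c)$ is a lower bound throughout $T\le\sqrt m$. This is consistent with the optimality statement in \cite{Tetek}, which concerns a single power of $T$ over the whole range.

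We do not know whether time $m^{1+o(1)}$ is possible for some fixed $\Delta>0$. By Lemma~\ref{lem:sparse}, it would suffice to prove $\mathcal P(\delta,1/2)$ for a single $\delta>0$.

\end{document}
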